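\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\rE}{\mathrm E}

\begin{document}
\title{Second-Order Coding Rate of Quantum Information\\ over Degradable Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimum second-order rate for the transmission of quantum information over every finite-dimensional degradable channel whose capacity-achieving output state is unique and positive definite. For every error $0<\epsilon<1$, Strassen's Gaussian approximation holds with the coherent information and its variance in place of the mutual information and its variance. The result covers the quantum erasure channel, the amplitude damping channel, every degradable channel with a qubit input and positive capacity, and every degradable channel whose capacity is not attained on a proper input subspace. The direct part was known. The new part is the matching converse, which is proved by an information spectrum method.
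\end{abstract}

\section{Introduction}
Strassen \cite{Str} showed that the best code for $n$ uses of a discrete memoryless channel with error $\epsilon$ carries $nC+\sqrt{nV}\,G^{-1}(\epsilon)+o(\sqrt n)$ nats, where $G$ is the standard Gaussian distribution function. Hayashi \cite{Hay} derived this formula and several extensions by the information spectrum method, and Polyanskiy, Poor and Verd\'u \cite{PPV} made it the basis of finite-length analysis. At the end of \cite{Hay}, Hayashi asked for a quantum extension and named non-commutativity as the obstacle.

Much of this program has been carried out for classical messages. Second-order formulas are known for quantum hypothesis testing \cite{TH,Li}, classical-quantum channels \cite{TT}, and entanglement-breaking channels \cite{SF}. The transmission of quantum information has been more resistant. Here the basic class with a single-letter capacity $Q$ consists of the degradable channels \cite{DS}. Tomamichel, Berta and Renes \cite{TBR} and Beigi, Datta and Leditzky \cite{BDL} proved that a Gaussian approximation is achievable. To our knowledge, a matching converse has been available only in special cases, such as the dephasing channel, in which a bound that allows extra classical communication happens to be tight \cite{TBR}. These cases do not include the unassisted erasure channel or the amplitude damping channel. In this paper we prove the matching converse for degradable channels, under a regularity condition on the optimum output.

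The classical converse rests on the freedom to replace the output distribution of a code by an auxiliary distribution \cite{HN,Hay}. In the quantum problem, the relevant observable is $\log\rho_E-\log\rho_B$, where $\rho_B$ and $\rho_E$ are the states of the receiver and the environment. The two logarithms have opposite signs, so only one of the replacements is free. The cost of the other can be of order $\sqrt n$ and can fluctuate on that scale.

We resolve this difficulty in three steps. First, the best input for a given decoder is an eigenvector, and the eigenvalue equation forces its coherent information to be $nQ-o(n)$. Second, this implies that a typical site of the environment is almost independent of all the other sites. Third, because of this independence, the log-likelihood ratio of the environment can be measured to precision $o(\sqrt n)$ while the state remains close to a possible output of the channel. After the measurement the cost is essentially a known number, and degradability shows that the receiver's term repays it.

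Section \ref{s2} states the main theorem, and Section \ref{s3} evaluates it for two channels. Section \ref{s4} compares it with earlier converse bounds. Section \ref{s5} examines the regularity condition. Section \ref{s6} prepares the notation and three lemmas. Two general bounds are stated in Section \ref{s7} and proved in Section \ref{s8}. Section \ref{s9} deduces the main theorem from them.

\section{Second order coding rate in degradable channels}\label{s2}
All spaces are finite-dimensional, logarithms are natural, and $H$ is the von Neumann entropy. An isometry $U:A\to B\otimes E$ defines a channel and its complement,
\[
\cN(\omega)=\Tr_E U\omega U^\dagger,\qquad \cN^c(\omega)=\Tr_B U\omega U^\dagger .
\]
We remove unused dimensions of $B$ and $E$, so that $\cN(1)$ and $\cN^c(1)$ are positive definite. The channel is \emph{degradable} if $\cN^c=\cD\circ\cN$ for some channel $\cD$.

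A code of size $M$ for $n$ uses consists of a state $\theta$ on $R\otimes A^{\otimes n}$ and a decoding channel $\mathcal R$ from $B^{\otimes n}$ to $R'$, where $\dim R=\dim R'=M$. Its fidelity is
\[
F=\Tr\big[\Phi\,(\mathrm{id}\otimes\mathcal R\circ\cN^{\otimes n})(\theta)\big],
\]
where $\Phi$ is a fixed maximally entangled state on $R\otimes R'$. Let $M^*(n,\epsilon)$ be the largest size of a code with $F\ge1-\epsilon$. A code is called an entanglement transmission code if $\theta$ is obtained by applying an encoding channel to one half of $\Phi$.

The coherent information and its maximum are
\[
I_c(\omega)=H(\cN(\omega))-H(\cN^c(\omega)),\qquad Q=\max_\omega I_c(\omega).
\]
For a degradable channel, $I_c$ is concave and $Q$ is the quantum capacity \cite{DS}. The number $I_c(\omega)$ is the expectation, in the state $U\omega U^\dagger$, of the observable
\[
z_\omega=1_B\otimes\log\cN^c(\omega)-\log\cN(\omega)\otimes1_E .
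\]
We write $V_\omega$ for its variance in the same state, and set
\[
\cV=\{\omega\mid I_c(\omega)=Q\},\qquad V^+=\max_{\omega\in\cV}V_\omega,\qquad V^-=\min_{\omega\in\cV}V_\omega,\qquad
V_\epsilon=\begin{cases}V^+&\epsilon\ge1/2\\ V^-&\epsilon<1/2.\end{cases}
\]
We call a degradable channel \emph{regular} if $\cN(\omega)$ is the same positive definite state $\sigma_B$ for all $\omega\in\cV$. The optimum input need not be unique or positive definite. The corresponding condition holds automatically for the capacity of a classical channel.

\begin{thm}\label{main}
For every regular degradable channel and every $0<\epsilon<1$,
\begin{equation}\label{eq:main}
\log M^*(n,\epsilon)=nQ+\sqrt{nV_\epsilon}\,G^{-1}(\epsilon)+o(\sqrt n).
\end{equation}
\end{thm}

The direct part is the following result of \cite{TBR} (see also \cite{BDL}): for every finite-dimensional channel and every $0<\epsilon<1$, there are entanglement transmission codes with $F\ge1-\epsilon$ and
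\begin{equation}\label{direct}
\log M\ge nQ+\sqrt{nV_\epsilon}\,G^{-1}(\epsilon)-O(\log n).
\end{equation}
We prove the converse part.

\begin{rem}\rm
By (\ref{direct}), the formula (\ref{eq:main}) also holds for entanglement transmission codes. It is unchanged by free classical communication from the sender to the receiver, because one may condition on the classical message with the largest fidelity.
\end{rem}

\section{Second order coding rate in erasure and amplitude damping channels}\label{s3}
The erasure channel on $\mathbb C^d$ replaces its input by a flag with probability $p$. For $0<p<1/2$ it is degradable, and $I_c(\omega)=(1-2p)H(\omega)$ \cite{BDS}. The only optimum input is $1/d$, so the channel is regular. The observable $z_{1/d}$ takes the value $\log d$ with probability $1-p$ and $-\log d$ with probability $p$. Hence
\begin{equation}\label{erasure}
\log M^*(n,\epsilon)=\Big(n(1-2p)+2\sqrt{np(1-p)}\,G^{-1}(\epsilon)\Big)\log d+o(\sqrt n).
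\end{equation}
This is the performance of a code that succeeds exactly when the number $K$ of erasures satisfies the quantum Singleton condition $\log M\le(n-2K)\log d$. Thus approximate, degenerate and non-additive codes gain nothing over that condition at order $\sqrt n$.

The amplitude damping channel is given by $U|0\rangle=|00\rangle$ and $U|1\rangle=\sqrt{1-\gamma}\,|10\rangle+\sqrt\gamma\,|01\rangle$. For $0<\gamma<1/2$ it is degradable with $Q>0$ \cite{GF}. By Lemma \ref{regular} below, it is regular and has a unique optimum input, which is diagonal by phase covariance. Let $q$ maximize $h((1-\gamma)q)-h(\gamma q)$, where $h$ is the binary entropy, and put $q_B=(1-\gamma)q$ and $q_E=\gamma q$. Then (\ref{eq:main}) holds with $Q=h(q_B)-h(q_E)$ and
\[
V^\pm=(1-q)\log^2\frac{1-q_E}{1-q_B}+q_B\log^2\frac{1-q_E}{q_B}+q_E\log^2\frac{q_E}{1-q_B}-Q^2 .
\]

\section{Comparison with earlier converse bounds}\label{s4}
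The bounds of \cite{TWW,TBR} are based on the Rains information. They remain valid when two-way classical communication is allowed after the transmission. For the erasure channel, that assistance raises the capacity from $(1-2p)\log d$ to $(1-p)\log d$. Consequently, those bounds differ from (\ref{erasure}) already in the first order.

The closest earlier work that uses degradability is that of Morgan and Winter \cite{MW}. They compared the environment with its copy produced by $\cD$, and obtained $\log M^*(n,\epsilon)\le nQ+O(\sqrt{n\log n})$ for every degradable channel and $\epsilon<1/2$. For such $\epsilon$, Theorem \ref{main} shows that the correction is negative whenever $V^->0$, and gives its coefficient.

Our first step, Theorem \ref{first}, also implies the first-order strong converse. We understand that proofs of the strong converse were announced in 2026, using polynomial approximation and quantum blowing-up arguments. We do not use them, and we do not claim that consequence as new. The contribution of this paper is the exact second-order term.

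\section{Properties of regular channels}\label{s5}
\begin{lem}\label{regular}
Let $\cN$ be degradable.
\begin{itemize}
\item[(i)] If every optimum input is positive definite, that is, if $Q$ is not attained on a proper subspace of $A$, then the optimum input is unique and $\cN$ is regular.
\item[(ii)] The hypothesis of (i) holds if $\dim A=2$ and $Q>0$.
\item[(iii)] For every $0<\delta<1$, the flagged mixture $(1-\delta)\cN\oplus\delta\,\mathrm{id}$ is degradable and satisfies the hypothesis of (i).
\end{itemize}
\end{lem}
\begin{IEEEproof}
(i) If there were two optimum inputs, concavity would give $I_c=Q$ on the segment between them. Since $I_c$ is real analytic on the positive definite states and continuous on all states, it would equal $Q$ on the entire chord containing this segment. The endpoints of the chord are singular, which is a contradiction. Finally, a positive definite input has a positive definite output.

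(ii) A singular qubit state is pure, and $I_c$ vanishes on pure states.

(iii) The complement is $(1-\delta)\cN^c\oplus\delta\Tr$, so the mixture is degradable, with coherent information $(1-\delta)I_c(\omega)+\delta H(\omega)$. Mix a singular $\omega$ with a small fraction $t$ of the maximally mixed state. Then $H$ increases by an amount of order $t\log(1/t)$, while the concave function $I_c$ decreases by at most $O(t)$. Hence $\omega$ is not optimum.
\end{IEEEproof}

By continuity, the hypothesis of (i) is stable under small perturbations within the degradable channels. By (iii), it can always be reached by an arbitrarily small perturbation if the output space may be enlarged.

\section{Notations of the information spectrum}\label{s6}
\subsection{Codes as vectors}
We work in $R\otimes(B\otimes E)^{\otimes n}$ and omit identity factors. For a vector $\xi$, the symbols $\xi_B$, $\xi_E$ and $\xi_{RB}$ denote the partial traces of $|\xi\rangle\langle\xi|$ onto $B^{\otimes n}$, $E^{\otimes n}$ and $R\otimes B^{\otimes n}$. For an operator, $\|\cdot\|$ is the operator norm. Let $\Pi_j$ be the projection $UU^\dagger$ at site $j$, and let $\Pi=\Pi_1\cdots\Pi_n$. The unit vectors $\psi$ with $\Pi\psi=\psi$ are exactly those produced from pure inputs. We call them \emph{output vectors}.

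A decoder defines the operator $T=(\mathrm{id}\otimes\mathcal R^\dagger)(\Phi)$ on $R\otimes B^{\otimes n}$, which satisfies
\[
0\le T\le1,\qquad \Tr_RT=\frac1M .
\]
The fidelity of a code with output vector $\psi$ is $\langle\psi|T|\psi\rangle$. For a fixed decoder, the largest fidelity over all inputs is the top eigenvalue $F$ of $\Pi T\Pi$. It is attained by an output vector satisfying
\begin{equation}\label{eigen}
\Pi T\psi=F\psi .
\end{equation}

\begin{lem}\label{decode}
For every vector $\xi$ and every operator $X$ on $B^{\otimes n}$,
\[
\|T^{1/2}X\xi\|^2\le\frac{\|\xi_E\|\,\Tr XX^\dagger}{M}.
\]
\end{lem}
\begin{IEEEproof}
The operators $\xi_{RB}$ and $\xi_E$ have the same nonzero eigenvalues. Therefore
$\Tr TX\xi_{RB}X^\dagger\le\|\xi_E\|\Tr T(1_R\otimes XX^\dagger)$, and we use $\Tr_RT=1/M$.
\end{IEEEproof}

\subsection{Log-likelihood ratios}
Let $\rho=\sum_\lambda\lambda P_\lambda$ and $\tau=\sum_\mu\mu P'_\mu$ be the spectral decompositions of two states, summed over positive eigenvalues, and suppose that $\rho\le\kappa\tau$. Following Nussbaum and Szko{\l}a \cite{NS}, let $L(\rho,\tau)$ be the random variable $\log(\lambda/\mu)$, where the pair $(\lambda,\mu)$ has probability $\lambda\Tr P_\lambda P'_\mu$. Imaginary powers of a singular state are made unitary by any fixed extension to its kernel.

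\begin{lem}\label{llr}
The variable $L=L(\rho,\tau)$ has the following properties.
\begin{itemize}
\item[(i)] $\rE e^{|L|}\le1+\kappa$.
\item[(ii)] $\|(\rho^{it}-\tau^{it})\psi\|^2\le t^2\,\rE L^2$ for every purification $\psi$ of $\rho$ and every real $t$.
\item[(iii)] For every $\delta>0$ there is a constant $c$, depending only on $\delta$ and $\kappa$, such that $\rE L^2\le\delta+c\|\rho-\tau\|_1$.
\end{itemize}
\end{lem}
The proof is given in the Appendix.

Now fix an output vector $\psi$. For $S\in\{B,E\}$, put $\rho_S=\psi_S$, and let $\rho_{S,-j}$ be its marginal with site $j$ removed. Given a positive definite state $\sigma_S$ on one copy of $S$, define
\[
u_S(t)=(\sigma_S^{\otimes n})^{-it}\rho_S^{it},\qquad
\ell_S^2=\sum_{j=1}^n\rE\,L(\rho_S,\sigma_S\otimes\rho_{S,-j})^2 ,
\]
where $\sigma_S$ occupies site $j$ in the $j$th term. Averaging over the $(\dim S)^2$ Weyl unitaries at site $j$ gives $\rho_S\le(\dim S)\,1\otimes\rho_{S,-j}$. So Lemma \ref{llr} applies to each term with $\kappa=(\dim S)\|\sigma_S^{-1}\|$, which does not depend on $n$. In particular, $\ell_S=O(\sqrt n)$.

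The next lemma is a version of the Efron--Stein inequality \cite{ES} for the isometry $U^{\otimes n}$.

\begin{lem}\label{es}
For all real $s$ and $t$,
\[
\|(1-\Pi)\,u_B(s)u_E(t)\psi\|\le|s|\ell_B+|t|\ell_E .
\]
\end{lem}
\begin{IEEEproof}
The unitary $u_{S,j}(t)=(\sigma_S^{\otimes n})^{-it}(\sigma_S^{it}\otimes\rho_{S,-j}^{it})$ acts trivially on site $j$. Hence $(1-\Pi_j)u_{B,j}(s)u_{E,j}(t)\psi=0$. Since operators on $B^{\otimes n}$ commute with operators on $E^{\otimes n}$,
\[
\|(1-\Pi_j)u_B(s)u_E(t)\psi\|\le\|(u_B(s)-u_{B,j}(s))\psi\|+\|(u_E(t)-u_{E,j}(t))\psi\| .
\]
Lemma \ref{llr}(ii) bounds both terms. The projections $\Pi_j$ commute, so $1-\Pi\le\sum_j(1-\Pi_j)$. Summing the squares and using Minkowski's inequality completes the proof.
\end{IEEEproof}

\section{General asymptotic bounds}\label{s7}
In the following, $n$ tends to infinity along an arbitrary subsequence, and we often suppress the index $n$. The first bound holds for every channel.

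\begin{thm}\label{first}
Consider codes whose output vectors satisfy (\ref{eigen}). If $\liminf F>0$ and $\liminf\frac1n\log M\ge r$, then
\[
\liminf\frac1n\big(H(\rho_B)-H(\rho_E)\big)\ge r .
\]
\end{thm}

The second bound replaces both $\rho_B$ and $\rho_E$ by product states. Let $\cN$ be degradable, let $\sigma_B$ be a positive definite state, and put $\sigma_E=\cD(\sigma_B)$. This state is positive definite, because it dominates a positive multiple of $\cD(\cN(1))=\cN^c(1)$. Define the observable
\begin{equation}\label{Z}
Z=\log\sigma_E^{\otimes n}-\log\sigma_B^{\otimes n},
\end{equation}
and let $\Pr_\varphi$ denote probability in the vector state $\varphi$.

\begin{thm}\label{second}
Consider codes with output vectors $\psi$ such that
\begin{equation}\label{local}
\frac1n\sum_{j=1}^n\|\rho_E-\sigma_E\otimes\rho_{E,-j}\|_1\to0 .
\end{equation}
For every $\eta>0$, there are output vectors $\varphi$ with $\|\varphi_B-\psi_B\|_1\to0$ and
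\[
F\le\Pr\nolimits_\varphi\{Z\ge\log M-3\eta\sqrt n\}+o(1).
\]
\end{thm}

\section{Proof of the general bounds}\label{s8}
\subsection{Proof of Theorem \ref{first}}
The observables $X_B=-\frac1n\log\rho_B$ and $X_E=-\frac1n\log\rho_E$ commute. Let $m_n$ be their joint distribution in $\psi$. They are nonnegative, and $\Pr_\psi\{X_S>\log\dim S+x\}\le e^{-nx}$. So the sequence $m_n$ is tight and uniformly integrable. Since $X_S$ has mean $H(\rho_S)/n$, it suffices to show that every weak limit point of $m_n$ is concentrated on $\{x_B-x_E\ge r\}$.

Fix $b_1,b_2$ with $b_1-b_2<r$. Let $f$ and $g$ be smooth, compactly supported functions with values in $[0,1]$, supported in $(-\infty,b_1]$ and $[b_2,\infty)$, respectively. The operators $f(X_B)$ and $g(X_E)$ are taken to vanish on the kernels of $\rho_B$ and $\rho_E$. Put $\xi=f(X_B)g(X_E)\psi$.

At most $e^{nb_1}$ eigenvalues of $\rho_B$ are at least $e^{-nb_1}$, so $\Tr f(X_B)^2\le e^{nb_1}$. The marginal of $g(X_E)\psi$ on the environment has norm at most $e^{-nb_2}$. Lemma \ref{decode} gives
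\[
\|T^{1/2}\xi\|^2\le e^{n(b_1-b_2)}/M\to0 .
\]
Next, Fourier inversion gives
\[
\xi=\iint\hat f(s)\hat g(t)\,\rho_B^{-is/n}\rho_E^{-it/n}\psi\,ds\,dt
\]
with rapidly decreasing $\hat f$ and $\hat g$. Apply Lemma \ref{es} with maximally mixed $\sigma_B$ and $\sigma_E$, for which $u_S(t)$ equals $\rho_S^{it}$ up to a phase. We obtain $\|(1-\Pi)\xi\|=O(n^{-1/2})$. Now (\ref{eigen}) yields
\[
F\int f(x_B)g(x_E)\,dm_n=F\langle\xi|\psi\rangle=\langle\Pi\xi|T\psi\rangle\le\|T^{1/2}\xi\|+\|(1-\Pi)\xi\|\to0 .
\]
Since $\liminf F>0$, no point with $x_B-x_E<r$ lies in the support of a limit point of $m_n$. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{second}}
By (\ref{local}) and Lemma \ref{llr}(iii), we have $\ell_E=o(\sqrt n)$. Put $w=\eta\sqrt n$. Write
\[
\rho_E=\sum_\lambda\lambda P_\lambda,\qquad\sigma_E^{\otimes n}=\sum_\mu\mu P'_\mu .
\]
The number $N$ of distinct eigenvalues $\mu$ is at most $(n+1)^{\dim E}$.

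\emph{Step 1: measuring the log-likelihood ratio.}
Fix a smooth real function $g$ supported in $[-1,1]$ with $\int g^2=1$, and let $g_w(x)=w^{-1/2}g(x/w)$. We take $n$ so large that $|g_w|\le1$. For real $y$, define
\[
\xi_y=\sum_{\lambda,\mu}g_w\Big(\log\frac\lambda\mu-y\Big)P'_\mu P_\lambda\psi .
\]
If $g_w(x)=\int\hat g_w(t)e^{itx}dt$, then $\xi_y=\int\hat g_w(t)e^{-ity}u_E(t)\psi\,dt$. By Plancherel's theorem, every operator $O$ satisfies
\begin{equation}\label{planch}
\int\|O\xi_y\|^2dy=\int\|O\,u_E(t)\psi\|^2\,\nu(dt),\qquad\nu(dt)=2\pi|\hat g_w(t)|^2dt .
\end{equation}
Here $\nu$ is a probability measure with $\int t^2\nu(dt)=w^{-2}\int(g')^2$. The unitary $u_E(t)$ commutes with $T$. Therefore (\ref{planch}) and Lemma \ref{es} give
\begin{equation}\label{keep}
\int\|T^{1/2}\xi_y\|^2dy=F,\qquad\int\|(1-\Pi)\xi_y\|^2dy=O(\ell_E^2/w^2)\to0 .
\end{equation}
Moreover, $\|\xi_y\|^2=\rE\,g_w(L-y)^2$ with $L=L(\rho_E,\sigma_E^{\otimes n})$. Lemma \ref{llr}(i) with $\kappa=\|\sigma_E^{-1}\|^n$ shows that
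\begin{equation}\label{tail}
\int_{|y|>n^2}\|\xi_y\|^2dy\le\Pr\{|L|>n^2-w\}\to0 .
\end{equation}

\emph{Step 2: the state of the environment.}
Only eigenvalues $\lambda\in[\mu e^{y-w},\mu e^{y+w}]$ contribute to $P'_\mu\xi_y$. This has two consequences. First,
\begin{equation}\label{flat}
\|(P'_\mu\xi_y)_E\|=\Big\|P'_\mu\sum_\lambda\lambda\,g_w\Big(\log\frac\lambda\mu-y\Big)^2P_\lambda P'_\mu\Big\|\le\mu e^{y+w}.
\end{equation}
Second, let $\Lambda_{y,\mu}\le P'_\mu$ be the projection onto the range of $P'_\mu\sum_{\lambda\ge\mu e^{y-w}}P_\lambda$. Its rank is at most $e^{w-y}/\mu$. So the projection $\Lambda_y=\sum_\mu\Lambda_{y,\mu}$ satisfies
\begin{equation}\label{test}
\Lambda_y\xi_y=\xi_y,\qquad\Tr\sigma_E^{\otimes n}\Lambda_y\le Ne^{w-y}.
\end{equation}

\emph{Step 3: transfer to the receiver.}
Let $\Gamma_y=(\cD^\dagger)^{\otimes n}(\Lambda_y)$, which acts on $B^{\otimes n}$. From $\cD(\sigma_B)=\sigma_E$ and $\cD\circ\cN=\cN^c$ we get
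\begin{equation}\label{gamma}
0\le\Gamma_y\le1,\qquad\Tr\sigma_B^{\otimes n}\Gamma_y\le Ne^{w-y},\qquad\Pi\Gamma_y\Pi=\Pi\Lambda_y\Pi .
\end{equation}
The last identity and (\ref{test}) imply
\[
\|(1-\Gamma_y)^{1/2}\Pi\xi_y\|=\|(1-\Lambda_y)\Pi\xi_y\|=\|(1-\Lambda_y)(1-\Pi)\xi_y\|\le\|(1-\Pi)\xi_y\| .
\]
Thus $\|(1-\Gamma_y)\xi_y\|\le2\|(1-\Pi)\xi_y\|$, and (\ref{keep}) gives
\begin{equation}\label{pass}
\int\|(1-\Gamma_y)\xi_y\|^2dy\to0 .
\end{equation}

\emph{Step 4: cancellation of $y$.}
Let $\Theta$ be the spectral projection $\{Z\ge\log M-3w\}$. Then $1-\Theta=\sum_\mu K_\mu\otimes P'_\mu$, where $K_\mu$ projects onto the eigenvectors of $\sigma_B^{\otimes n}$ with eigenvalues greater than $\mu e^{3w}/M$. Since $K_\mu\le Me^{-3w}\mu^{-1}\sigma_B^{\otimes n}$, (\ref{gamma}) gives
\[
\Tr K_\mu\Gamma_y^2\le\Tr K_\mu\Gamma_y\le MN\mu^{-1}e^{-2w-y}.
\]
Apply Lemma \ref{decode} to the vector $P'_\mu\xi_y$ and the operator $K_\mu\Gamma_y$, and use (\ref{flat}). The factors $M$, $\mu$ and $e^y$ cancel. The terms for different $\mu$ are orthogonal because $P'_\mu$ commutes with $T$. Hence
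\[
\|T^{1/2}(1-\Theta)\Gamma_y\xi_y\|^2=\sum_\mu\|T^{1/2}K_\mu\Gamma_yP'_\mu\xi_y\|^2\le N^2e^{-w}.
\]
Together with (\ref{tail}), this shows that
\begin{equation}\label{small}
\int\|T^{1/2}(1-\Theta)\Gamma_y\xi_y\|^2dy\le2n^2N^2e^{-w}+o(1)\to0 .
\end{equation}
Now write
\[
\xi_y=\Theta\xi_y+(1-\Theta)\Gamma_y\xi_y+(1-\Theta)(1-\Gamma_y)\xi_y .
\]
Apply $T^{1/2}$ and the triangle inequality in $L^2(dy)$. By (\ref{keep}), (\ref{pass}), (\ref{small}) and (\ref{planch}),
\begin{equation}\label{average}
F\le\int\|\Theta\xi_y\|^2dy+o(1)=\int\|\Theta u_E(t)\psi\|^2\nu(dt)+o(1).
\end{equation}

\emph{Step 5: the choice of $\varphi$.}
Choose $s_n\to\infty$ so slowly that $s_n\ell_E/w\to0$. Chebyshev's inequality gives $\nu\{|t|>s_n/w\}\to0$. By (\ref{average}), there is a $t_n$ with $|t_n|\le s_n/w$ and
\[
F\le\|\Theta u_E(t_n)\psi\|^2+o(1).
\]
Let $\varphi$ be the normalization of $\Pi u_E(t_n)\psi$. Lemma \ref{es} gives $\|\varphi-u_E(t_n)\psi\|\to0$. The vectors $u_E(t_n)\psi$ and $\psi$ have the same marginal on $B^{\otimes n}$, so $\varphi$ has both required properties. \hfill$\blacksquare$

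\section{Proof of the degradable case}\label{s9}
In this section $\cN$ is a regular degradable channel, $\sigma_B$ is its optimum output, and $\sigma_E=\cD(\sigma_B)$. Since $I_c(\omega)$ depends only on $\cN(\omega)$,
\begin{equation}\label{optset}
\cV=\{\omega\mid\cN(\omega)=\sigma_B\}.
\end{equation}
For all $\omega\in\cV$, the observable $z_\omega$ equals $z=\log\sigma_E-\log\sigma_B$. The observable $Z$ in (\ref{Z}) is the sum of $n$ copies of $z$. The derivative of $I_c$ at an optimum input, in the direction of an arbitrary state $\omega$, is $\Tr U\omega U^\dagger z-Q$. It cannot be positive, so
\begin{equation}\label{kkt}
\Tr U\omega U^\dagger z\le Q\qquad\text{for every input state }\omega .
\end{equation}

\subsection{Structure of nearly optimum inputs}
\begin{lem}\label{rigid}
Suppose that output vectors $\psi$ satisfy $H(\rho_B)-H(\rho_E)\ge nQ-o(n)$. Then (\ref{local}) holds, and the two-site marginals of $\rho_B$ satisfy
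\begin{equation}\label{pairs}
\frac1{n^2}\sum_{k<j}\|\rho_{B_kB_j}-\sigma_B\otimes\sigma_B\|_1\to0 .
\end{equation}
\end{lem}
\begin{IEEEproof}
We first consider one use of the channel and a state $\omega$ on $A\otimes Y$, where $Y$ is an arbitrary system. Put
\[
J(\omega)=H(BY)-H(EY),\qquad\Delta(\omega)=(\cN\otimes\mathrm{id})(\omega)-\sigma_B\otimes\omega_Y .
\]
Dilate $\cD$ to an isometry $B\to E'\otimes C$. Then $J(\omega)=H(C|E'Y)$ \cite{DS}. By strong subadditivity, $J$ does not decrease when $Y$ is measured. For a measurement $\{\Lambda,1-\Lambda\}$ with outcome probabilities $p_1,p_2$ and conditional inputs $\omega_1,\omega_2$, this gives
\begin{equation}\label{measure}
J(\omega)\le p_1I_c(\omega_1)+p_2I_c(\omega_2)\le Q .
\end{equation}

Fix $\delta>0$. By compactness and regularity, there is a constant $c$ such that every state $\omega'$ on $A$ satisfies $\|\cN(\omega')-\sigma_B\|_1\le\delta+c(Q-I_c(\omega'))$. With (\ref{measure}), we obtain
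\[
\|\Tr_Y\Lambda\Delta(\omega)\|_1=p_1\|\cN(\omega_1)-\sigma_B\|_1\le\delta+c(Q-J(\omega))
\]
for all $0\le\Lambda\le1$. Expand $\Delta(\omega)=\sum_aX_a\otimes\Delta_a$ in a Hilbert--Schmidt orthonormal basis of Hermitian operators $X_a$ on $B$. The last bound applies to each $|\Tr\Lambda\Delta_a|$, so twice that bound applies to $\|\Delta_a\|_1$. Therefore
\begin{equation}\label{stable}
\|\Delta(\omega)\|_1\le2(\dim B)^{5/2}\big(\delta+c(Q-J(\omega))\big).
\end{equation}
The constants do not depend on $Y$.

We now use the telescoping argument of Csisz\'ar and K\"orner \cite{CK}. Let $Y_j=B_1\cdots B_{j-1}E_{j+1}\cdots E_n$. Let $\omega^{(j)}$ be the state on $A_j\otimes Y_j$ obtained from the input by applying $\cN$ before site $j$ and $\cN^c$ after it. Then
\[
\sum_jJ(\omega^{(j)})=H(\rho_B)-H(\rho_E)\ge nQ-o(n).
\]
Since $\delta$ is arbitrary, (\ref{stable}) shows that the numbers $\delta_j=\|\Delta(\omega^{(j)})\|_1$ satisfy $\sum_j\delta_j=o(n)$.

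Applying $\cD$ to $B_1,\ldots,B_j$ maps $\Delta(\omega^{(j)})$ to $\rho_E-\sigma_E\otimes\rho_{E,-j}$. This proves (\ref{local}). Partial traces give $\|\rho_{B_kB_j}-\rho_{B_k}\otimes\sigma_B\|_1\le\delta_j$ for $k<j$, and $\|\rho_{B_k}-\sigma_B\|_1\le\delta_k$. This proves (\ref{pairs}).
\end{IEEEproof}

\subsection{Central limit theorem for entangled inputs}
Let $W$ be a standard Gaussian variable, and define
\[
\Psi(a)=\max_{V^-\le v\le V^+}\Pr\{\sqrt v\,W\ge a\}.
\]
\begin{lem}\label{clt}
If the marginals $\varphi_B$ of output vectors $\varphi$ satisfy (\ref{pairs}), then for every real $a$,
\[
\limsup\Pr\nolimits_\varphi\{Z\ge nQ+a\sqrt n\}\le\Psi(a).
\]
\end{lem}
\begin{IEEEproof}
Pass to a subsequence along which the upper limit is attained. Average the input state on $A^{\otimes n}$ over all permutations, which does not change the distribution of $Z$. Let $x_j$ be the outcome of measuring $z-Q$ at site $j$. These variables are exchangeable and uniformly bounded, and $\sum_jx_j$ has the distribution of $Z-nQ$.

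Along a further subsequence, the $k$-site marginal of the input converges for every $k$. The limits form a consistent, permutation-invariant family. The quantum de Finetti theorem \cite{HM} states that such a family has the form $\int\omega^{\otimes k}\pi(d\omega)$ for a probability measure $\pi$ on states. By (\ref{pairs}), $\int\cN(\omega)^{\otimes2}\pi(d\omega)=\sigma_B^{\otimes2}$. Hence $\int\Tr(\cN(\omega)-\sigma_B)^2\pi(d\omega)=0$, and (\ref{optset}) shows that $\pi$ is concentrated on $\cV$. Convergence of moments now gives
\begin{equation}\label{lln}
\frac1n\sum_jx_j\to0\ \text{ in probability},\qquad v_n:=\frac1n\sum_jx_j^2\to V_\omega\ \text{ in distribution},
\end{equation}
where $\omega$ has the law $\pi$.

Conditionally on $x_1,\ldots,x_{j-1}$, site $j$ is in the state $U\omega'U^\dagger$ for some input $\omega'$. So (\ref{kkt}) implies $m_j:=\rE[x_j|x_1,\ldots,x_{j-1}]\le0$. Consequently, the martingale
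\[
S_n=\sum_j(x_j-m_j)
\]
satisfies $S_n\ge\sum_jx_j$. It has bounded increments, so $S_n/n\to0$ in probability. By (\ref{lln}), $\frac1n\sum_j|m_j|\to0$ in probability, and the same follows for $\frac1n\sum_jm_j^2$. The law of large numbers for bounded martingale differences, applied to $x_j^2$, then gives
\[
\frac1n\sum_j\mathrm{Var}(x_j|x_1,\ldots,x_{j-1})-v_n\to0\quad\text{in probability}.
\]

Let $k=\lfloor n^{1/4}\rfloor$ and $\hat v_n=\frac1k\sum_{j\le k}x_j^2$. Exchangeability gives $\rE(v_n-\hat v_n)^2=O(1/k)$. The first $k$ terms contribute $o(\sqrt n)$ to $S_n$. Conditionally on them, the normalized total conditional variance of the remaining terms is therefore close in probability to the constant $\hat v_n$, except on a set of initial outcomes of vanishing probability.

We use the martingale central limit theorem \cite{HH}: if the increments are uniformly bounded and the total conditional variance divided by $n$ tends in probability to a constant $v\ge0$, then the martingale divided by $\sqrt n$ tends in distribution to $\sqrt v\,W$. Apply it conditionally, along any sequence of non-exceptional initial outcomes for which $\hat v_n$ converges. By compactness, it follows that
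\[
\rE\big[e^{itS_n/\sqrt n}\,\big|\,x_1,\ldots,x_k\big]-e^{-t^2\hat v_n/2}\to0\quad\text{in probability}
\]
for every $t$. Thus $S_n/\sqrt n$ converges in distribution to $\sqrt{V_\omega}\,W$, with $\omega$ and $W$ independent. Since $V_\omega\in[V^-,V^+]$ and $[a,\infty)$ is closed, the lemma follows.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{main}}
By (\ref{direct}), only the converse remains. Put $a^*=\sqrt{V_\epsilon}\,G^{-1}(\epsilon)$. Suppose that, for some $a>a^*$ and infinitely many $n$, there is a code with $\log M\ge nQ+a\sqrt n$ and $F\ge1-\epsilon$. Replacing its input by the best one for its decoder, we may assume (\ref{eigen}).

Theorem \ref{first} gives $H(\rho_B)-H(\rho_E)\ge nQ-o(n)$. Lemma \ref{rigid} then gives (\ref{local}) and (\ref{pairs}). Choose $\eta>0$ such that $a'=a-3\eta>a^*$, and take the vectors $\varphi$ of Theorem \ref{second}. They also satisfy (\ref{pairs}), because $\|\varphi_B-\psi_B\|_1\to0$. Theorem \ref{second} and Lemma \ref{clt} yield
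\[
1-\epsilon\le\limsup F\le\Psi(a').
\]

It remains to check that $\Psi(a')<1-\epsilon$. If $\epsilon\ge1/2$, then $a'>0$ and $\Psi(a')=G(-a'/\sqrt{V^+})<1-\epsilon$, where the middle expression is $0$ when $V^+=0$. If $\epsilon<1/2$ and $a'>0$, then $\Psi(a')\le1/2<1-\epsilon$. If $\epsilon<1/2$ and $a'\le0$, then $a^*<0$, so $V^->0$ and $\Psi(a')=G(-a'/\sqrt{V^-})<1-\epsilon$. Each case gives a contradiction. \hfill$\blacksquare$

\section{Concluding remarks and future study}
For regular degradable channels, the second-order rate of quantum communication has the same form as in Strassen's theorem, including the change from $V^-$ to $V^+$ at $\epsilon=1/2$. In particular, arbitrary entangled inputs give no gain at order $\sqrt n$ over random codes built from a single-letter input state.

We have not settled degradable channels that fail to be regular, such as the erasure channel with $p=1/2$. When the optimum output is not unique, nearly optimum inputs need not satisfy (\ref{local}), and we do not know whether the second-order coefficient has a single-letter expression. The order of the remainder in (\ref{eq:main}) is also left open, as are the corresponding problems for private communication and for infinite-dimensional channels with an energy constraint.

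\appendix
We prove Lemma \ref{llr}.

(i) We have $\rE e^{-L}=\sum_{\lambda,\mu}\mu\Tr P_\lambda P'_\mu\le1$. With the inverse taken on the support of $\tau$, the assumption $\rho\le\kappa\tau$ gives $\|\rho^{1/2}\tau^{-1}\rho^{1/2}\|\le\kappa$. Hence $\rE e^L=\Tr\rho^2\tau^{-1}\le\kappa$.

(ii) The support of $\rho$ lies in that of $\tau$, so the extensions to the kernels play no role. We have $\langle\tau^{it}\psi|\rho^{it}\psi\rangle=\Tr\tau^{-it}\rho^{1+it}=\rE e^{itL}$. The squared norm is therefore $2\rE(1-\cos tL)\le t^2\rE L^2$.

(iii) The Powers--St{\o}rmer inequality \cite{PS} states that $\Tr(\sqrt\rho-\sqrt\tau)^2\le\|\rho-\tau\|_1$. It gives
\[
\rE(1-e^{-L/2})^2\le2-2\Tr\sqrt\rho\sqrt\tau\le\|\rho-\tau\|_1 .
\]
There is a constant $c=c(\delta,\kappa)$ such that $x^2\le\frac{\delta}{1+\kappa}e^{|x|}+c(1-e^{-x/2})^2$ for all real $x$. Indeed, the first term suffices for large $|x|$, and the second suffices on any bounded interval. Taking expectations and using (i) proves the claim.

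\begin{thebibliography}{99}
\bibitem{Str} V. Strassen, ``Asymptotische Absch\"atzungen in Shannons Informationstheorie,'' in \emph{Trans. Third Prague Conf. Inf. Theory}, 1962, pp. 689--723.
\bibitem{Hay} M. Hayashi, ``Information spectrum approach to second-order coding rate in channel coding,'' \emph{IEEE Trans. Inf. Theory}, vol. 55, pp. 4947--4966, 2009; arXiv:0801.2242.
\bibitem{PPV} Y. Polyanskiy, H. V. Poor, and S. Verd\'u, ``Channel coding rate in the finite blocklength regime,'' \emph{IEEE Trans. Inf. Theory}, vol. 56, pp. 2307--2359, 2010.
\bibitem{TH} M. Tomamichel and M. Hayashi, ``A hierarchy of information quantities for finite block length analysis of quantum tasks,'' \emph{IEEE Trans. Inf. Theory}, vol. 59, 2013.
\bibitem{Li} K. Li, ``Second-order asymptotics for quantum hypothesis testing,'' \emph{Ann. Statist.}, vol. 42, 2014.
\bibitem{TT} M. Tomamichel and V. Y. F. Tan, ``Second-order asymptotics for the classical capacity of image-additive quantum channels,'' \emph{Commun. Math. Phys.}, vol. 338, 2015.
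\bibitem{SF} Z. Song and K. Fang, ``Second-order classical capacity of several classes of quantum channels,'' arXiv:2612.05246, 2026.
\bibitem{DS} I. Devetak and P. W. Shor, ``The capacity of a quantum channel for simultaneous transmission of classical and quantum information,'' \emph{Commun. Math. Phys.}, vol. 256, 2005.
\bibitem{TBR} M. Tomamichel, M. Berta, and J. M. Renes, ``Quantum coding with finite resources,'' \emph{Nature Commun.}, vol. 7, 11419, 2016.
\bibitem{BDL} S. Beigi, N. Datta, and F. Leditzky, ``Decoding quantum information via the Petz recovery map,'' \emph{J. Math. Phys.}, vol. 57, 082203, 2016.
\bibitem{HN} M. Hayashi and H. Nagaoka, ``General formulas for capacity of classical-quantum channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 49, 2003.
\bibitem{BDS} C. H. Bennett, D. P. DiVincenzo, and J. A. Smolin, ``Capacities of quantum erasure channels,'' \emph{Phys. Rev. Lett.}, vol. 78, 1997.
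\bibitem{GF} V. Giovannetti and R. Fazio, ``Information-capacity description of spin-chain correlations,'' \emph{Phys. Rev. A}, vol. 71, 032314, 2005.
\bibitem{TWW} M. Tomamichel, M. M. Wilde, and A. Winter, ``Strong converse rates for quantum communication,'' \emph{IEEE Trans. Inf. Theory}, vol. 63, 2017.
\bibitem{MW} C. Morgan and A. Winter, ```Pretty strong' converse for the quantum capacity of degradable channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 60, 2014.
\bibitem{NS} M. Nussbaum and A. Szko{\l}a, ``The Chernoff lower bound for symmetric quantum hypothesis testing,'' \emph{Ann. Statist.}, vol. 37, 2009.
\bibitem{ES} B. Efron and C. Stein, ``The jackknife estimate of variance,'' \emph{Ann. Statist.}, vol. 9, 1981.
\bibitem{CK} I. Csisz\'ar and J. K\"orner, ``Broadcast channels with confidential messages,'' \emph{IEEE Trans. Inf. Theory}, vol. 24, 1978.
\bibitem{HM} R. L. Hudson and G. R. Moody, ``Locally normal symmetric states and an analogue of de Finetti's theorem,'' \emph{Z. Wahrsch. Verw. Gebiete}, vol. 33, 1976.
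\bibitem{HH} P. Hall and C. C. Heyde, \emph{Martingale Limit Theory and Its Application}. Academic Press, 1980, ch. 3.
\bibitem{PS} R. T. Powers and E. St{\o}rmer, ``Free states of the canonical anticommutation relations,'' \emph{Commun. Math. Phys.}, vol. 16, 1970.
\end{thebibliography}
\end{document}
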